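# Gluing figure eight bubbles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Gromov compactness and gluing for pseudoholomorphic quilts whose seams collide. Any number of strips may shrink, at unrelated speeds, while arbitrary trees of figure eight, disc and sphere bubbles form. Without monotonicity or regularity assumptions, this gives local finite-dimensional reductions for the compactified moduli spaces of witch balls. We then prove, for exact Lagrangians and over $\mathbb F_2$, the prediction of Bottman and Wehrheim that the count of figure eight bubbles is a bounding cochain on an immersed geometric composition, and that twisting by it recovers quilted Floer homology.

## 1. Introduction

Ma'u's gluing theorem [M] underlies the $A_\infty$ functors of [MWW]. In a quilted disc the seam is tangent to the boundary at the output. Ma'u replaces this tangency by a strip-like end, so no strip ever shrinks, and the functors take values in formal sequences of correspondences. To obtain actual Lagrangians from quilted discs, one keeps the tangency and lets strips shrink to width zero. Then *figure eight bubbles* form.

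The best previous results are the following.

* Wehrheim and Woodward [WW1] shrink one strip when the composition is embedded and bubbling is excluded by monotonicity or exactness.
* Bottman [B1] proves width-independent elliptic estimates and removes the singularity of a figure eight.
* Bottman and Wehrheim [BW1] prove convergence up to bubbling for one shrinking strip, deferring full compactness and the construction of charts. They predict that figure eights define a curved functor, and in particular a bounding cochain that corrects the isomorphism of [WW1].
* Their adiabatic Fredholm theory [BW2] gives finite-dimensional reductions for strip shrinking without bubbles. They point out that one also needs several strips shrinking at arbitrary ratios, coupled with the gluing of bubbles. Colliding seams are the obstacle to the symplectic $(A_\infty,2)$-category named in [AB, §4].
* Fukaya [F], building on [LL], avoids strip shrinking. He obtains functors and a bounding cochain on the composition in great generality, by an algebraic induction rather than a count of figure eights.
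* Gao [G] discusses figure eight gluing in the wrapped setting without the analytic details. Zhang [Z] studies examples on surfaces.

We prove the missing compactness and gluing theorems (Theorems A and B) and apply them (Theorem C and Corollary D).

### 1.1 Quilts

Fix symplectic manifolds $M_0,\dots,M_r$ with compatible almost complex structures $J_i$, and proper Lagrangian immersions $L_i\to M_{i-1}^-\times M_i$. All maps are assumed to stay in fixed compact sets. For $j<k$ put $L_{jk}=L_{j+1}\times_{M_{j+1}}\cdots\times_{M_{k-1}}L_k$. As in [B1, BW1], we assume that compositions are cleanly immersed:

* **(T)** Each $L_{jk}$ is cut out transversely. Hence $L_{jk}\to M_j^-\times M_k$ is a Lagrangian immersion.
* **(C)** Each $C_{jk}=L_{jk}\times_{M_j\times M_k}L_{jk}$ is cut out cleanly.

Put $C_{jj}=M_j$, and write $z=s+\sqrt{-1}\,t$. Heights $-\infty=y_0<y_1\le\dots\le y_r<y_{r+1}=\infty$ determine *seams* $\ell_i=\{t=y_i\}$ and *patches* $S_i=\{y_i\le t\le y_{i+1}\}$.

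A *quilt* on an open subset of $\mathbb C$ consists of smooth maps $u_i:S_i\to M_i$ and lifts $\gamma_i:\ell_i\to L_i$ of $(u_{i-1},u_i)|_{\ell_i}$, with $\partial_tu_i=J_i\partial_su_i$ in the interior of $S_i$. Its energy is $\sum\int|\partial_su_i|^2=\sum\int u_i^*\omega_i$. A patch of width zero carries no equation, so coincident seams impose the composed correspondence.

Finite energy quilts on $\mathbb C$ minus finitely many marked points are Bottman's *witch balls*. For $r=2$ they are figure eights. For $M_0=M_r=\mathrm{pt}$ they are quilted Floer strips. Several Lagrangians on one seam are covered by taking $L_i$ disconnected.

On a patch of finite positive width we also allow a smooth path $J_{i,\tau}$ of compatible structures, where $\tau\in[0,1]$ is the relative height. The path must be sufficiently $C^0$-close to $J_i$, as specified after Lemma 3.1.

A *piece* of a set $U$ is a connected component of some $S_i\cap U$. The *oscillation* of $u$ on $U$ is the largest diameter of the image of a piece.

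### 1.2 Nodal quilts

A *nodal domain* $\Sigma_0$ is a finite rooted tree of planes $\mathbb C_\alpha$ with coordinates $z_\alpha$. Each plane carries an interval of patches, with heights $y_{\alpha,i}$, and finitely many *special points*. The root carries all patches. A special point $p$ is either a marked point or a node at which a child $\alpha'$ is attached. The child carries exactly the patches containing $p$. On its unbounded patches it inherits the structures $J_{i,\tau}$ at $p$.

A *nodal quilt* is a finite energy quilt on each punctured plane. By Section 3 it has a limit in some $C_{jk}$ at each special point and at each $\infty$. We require the limit at a node to equal the child's limit at $\infty$. The quilt is *stable* if every plane of zero energy has two special points, or has a special point and a seam that misses it.

Let $B$ be a metric space with base point $0$. A *family* $(\Sigma_b)_{b\in B}$ is given by continuous deformations $y_{\alpha,i}(b)$ and $p(b)$ of these data, together with continuous functions $\lambda_p(b)\ge0$ vanishing at $0$. We require the heights to remain weakly increasing, and
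$$y_{\alpha,i}(b)=\operatorname{Im}p(b)+\lambda_p(b)\,y_{\alpha',i}(b)$$
for each seam through $p(0)$. At marked points $\lambda_p\equiv0$. The domain $\Sigma_b$ is obtained by identifying $z_\alpha=p+\lambda_pz_{\alpha'}$ whenever $\lambda_p>0$. This includes the degenerations of witch curves [B2], and unstable domains as well.

Cut $\Sigma_b$ along the *middle circles* $|z_\alpha-p|=\lambda_p^{1/2}$ into regions $\Sigma_b^\alpha\subset\mathbb C_\alpha$. On $\Sigma_b^\alpha$ let $d$ be the distance to the special points of $\mathbb C_\alpha$, and define a scale and a weight by
$$\rho=\min(d,\,1+|z_\alpha|),\qquad w=\min(1,\,d,\,|z_\alpha|^{-1}).$$

Let $b_n\to0$. Quilts $u_n$ on $\Sigma_{b_n}$ *converge* to $u$ if two conditions hold.

1. The maps and lifts converge locally uniformly on each punctured plane. That is, $u_{n,i}(z_n)\to u_i(z)$ whenever $z_n\to z$ with $z_n$ in the $i$-th patch, and likewise for the lifts.
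2. The oscillation of $u_n$ on $\{w\le\theta\}$ tends to zero as $n\to\infty$ and then $\theta\to0$.

Convergence over other points of $B$ is defined by changing the base point. This is the usual metrizable topology of uniform convergence in a nodal family.

**Theorem A (compactness).** *Consider a sequence of stable quilts on $\mathbb C$ with arbitrary heights, bounded energy and a bounded number of marked points. After affine reparametrization, a subsequence converges to a stable nodal quilt in a family over $\mathbb N\cup\{\infty\}$. No energy is lost.*

For gluing we allow a small parameter $a$ in a finite-dimensional vector space $E$, and the equation
$$\partial_tu_i=A_i\,\partial_su_i+H_i.\tag{1}$$
On $\mathbb C_\alpha$, the endomorphisms $A_i$ and vector fields $H_i$ depend smoothly on $(a,z_\alpha,\tau,u_i)$, and continuously in $C^\infty$ on $b$. We require $A_i=J_{i,\tau}$ when $a=0$. We also require $(A_i,H_i)=(J_{i,\tau},0)$ outside a compact subset of the punctured plane. The parameter $a$ can record obstruction spaces and motions of special points.

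Let $Z$ be the space of triples $(b,a,u)$, where $u$ is a nodal solution of (1) on $\Sigma_b$. Fix $(0,0,u^0)\in Z$. Let $D_0$ be the linearization in $(a,u)$ on the fixed domain $\Sigma_0$, defined in §4.1. A *coordinate function* on $Z$ is a linear function of $a$, or a function $h(u_i(z))$. Here $h$ is smooth, and $z$ is a non-special interior point of a patch of $\Sigma_0$, which may move continuously with $b$.

**Theorem B (gluing).**

1. *$D_0$ is Fredholm. It becomes surjective after we add to $H$ finitely many terms supported in the interiors of patches, with coefficients that are new coordinates on $E$.*
2. *Suppose $D_0$ is surjective, with kernel of dimension $d$. Let $\Pi$ be a $d$-tuple of coordinate functions with $d\Pi$ injective on $\ker D_0$; such tuples exist. Then $(b,\Pi)$ maps an open neighbourhood of $(0,0,u^0)$ in $Z$ homeomorphically onto an open subset of $B\times\mathbb R^d$. In this chart every coordinate function is smooth along $\mathbb R^d$, with all derivatives jointly continuous.*
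3. *At every point of this neighbourhood the linearized operator is surjective of index $d$.*

Thus, with no regularity assumption, $Z$ is locally the zero set of a fibrewise smooth map from an open subset of $B\times\mathbb R^d$ to a finite-dimensional vector space.

### 1.3 The figure eight functor

Let $N$ and $M$ be Liouville manifolds, and put $P=N\times M$. Let $L\to P$ be a closed exact immersed Lagrangian. Let $K\subset N$ be a closed exact embedded Lagrangian, or the diagonal in $N=N_1\times N_1^-$. Their composition is $\Lambda=L\times_NK\to M$. We assume general position:

* $L$ is transverse to $K\times M$ and has no double point on it;
* the only self-intersections of $L$ and of $\Lambda$ are transverse double points, at which the primitive $f$ of the Liouville form takes distinct values.

A *chord* is an ordered double point $(x_-,x_+)$ with positive action $f(x_+)-f(x_-)$. We regard a disc as an upper half-plane. It has an output chord, formed by its limits at $-\infty$ and $+\infty$. It has input chords, formed by its left and right limits at boundary punctures.

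The Chekanov–Eliashberg algebra $\mathcal A(L)$ is the free unital $\mathbb F_2$-algebra on the chords. Its differential sends $x$ to the sum of the input words of the rigid discs with output $x$. It is dual to the curved $A_\infty$ algebra spanned by the chords. Its augmentations are the bounding cochains supported on chords (see [JKL, §4]).

Choose $J_N$ and $J_M$ convex at infinity, with $J_N=J_{N_1}\oplus(-J_{N_1})$ in the diagonal case. Choose $J_P$ equal to $J_N\oplus J_M$ outside a compact set. We take $J_P$ and $J_M$ so that the discs defining $\mathcal A(L)$ and $\mathcal A(\Lambda)$ are regular. By [EES, Prop. 2.3 and Rem. 2.4], this holds generically among structures that are integrable near the double points and make the sheets real analytic there.

A *quilted disc* is a quilt for the sequence
$$\mathrm{pt}\xrightarrow{\ L\ }P\xrightarrow{\ K\times\Delta_M\ }M$$
with heights $0$ and $1$. It has input chords of $L$ on the first seam and an output chord of $\Lambda$ at $\infty$. The domains are Ma'u's quilted discs with the tangency kept. For a split structure on $P$, these quilts unfold to the figure eights of $(K,L)$.

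Let $\Phi(x)$ be the sum of the input words of the rigid quilted discs with output $x$, the empty word included. Extend $\Phi$ multiplicatively.

Let $Q\subset M$ be a closed exact embedded Lagrangian that is transverse to $\Lambda$ and misses its double points. Strips between $\Lambda$ and $Q$ are discs of the above kind for $\Lambda\sqcup Q$, after a shift of the primitive on $Q$. We choose $J_M$ regular for these too. For $x,x'\in\Lambda\cap Q$, let $d(x,x')\in\mathcal A(\Lambda)$ count the rigid strips with their input words. Let $d_\delta(x,x')\in\mathcal A(L)$ count the rigid quilted strips for $(L,K\times\Delta_M,Q)$ with heights $0,\delta,1$.

**Theorem C.** *For a generic small compactly supported perturbation $J_{P,\tau}$ of $J_P$ with $J_{P,0}=J_P$, the following hold.*

1. *$\Phi:\mathcal A(\Lambda)\to\mathcal A(L)$ is a homomorphism of differential algebras.*
2. *For all small $\delta>0$, the rigid quilted strips are regular and $d_\delta(x,x')=\Phi(d(x,x'))$.*

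**Corollary D (the Bottman–Wehrheim prediction, exact case).** *Let $L_{01}$ and $L_{12}$ be closed exact embedded correspondences between Liouville manifolds. Suppose their composition is immersed, with only transverse double points of nonzero action. Then the mod 2 count $\mathbf 8$ of rigid figure eight bubbles, perturbed as in Theorem C, is a bounding cochain on $L_{01}\circ L_{12}$. For closed exact embedded $L_0,L_2$ in general position,*
$$HF(L_0,L_{01},L_{12},L_2)\cong HF\big(L_0,(L_{01}\circ L_{12},\mathbf 8),L_2\big).$$

**Method.** Two ideas drive the proofs. We measure a map on a thin strip by its best $W^{1,q}$ extension to the plane. We also treat the seam conditions as equations, instead of building them into the function space. The linear problem then has an inverse bounded independently of all widths (Proposition 2.1). The remaining tools are classical: three-annulus arguments after L. Simon, blow-up proofs of weighted estimates, soft rescaling [MS], and fibrewise gluing charts as in [P].

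**Scope.** Theorems A and B do not use exactness. We do not construct orientations, a global virtual theory, or the full $(A_\infty,2)$-category. The algebraic results are proved only in the exact setting above.

## 2. An inverse that is uniform in the widths

Let $q>2$. For a patch or seam $S$ in a disc or cylinder $U$, let $\mathcal W^q(S)$ be the space of restrictions to $S$ of functions in $W^{1,q}(U)$, with the norm
$$\|\xi\|_{\mathcal W^q(S)}=\inf\{\|\tilde\xi\|_{W^{1,q}(U)}:\tilde\xi|_S=\xi\}.$$
The following facts pass to the quotient from $W^{1,q}(U)$, so their constants **do not depend on $S$**.

* $\mathcal W^q(S)$ embeds in $C^{0,1-2/q}$ and is a Banach algebra.
* Composition with a smooth function is a smooth map, with derivatives bounded on bounded sets.
* Restriction to a seam, and $\nabla:\mathcal W^q(S)\to L^q(S)$, are bounded.

For a patch of width zero, $L^q(S)=0$. On a full line or circle, Gagliardo's trace theorem says that $\|g\|_{\mathcal W^q}^q$ is equivalent to the $W^{1-1/q,q}$ expression
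$$\int|g|^q+\iint\frac{|g(s)-g(s')|^q}{|s-s'|^q}\,ds\,ds'.\tag{2}$$

Let $V_0,\dots,V_r$ be symplectic vector spaces with compatible $J_i$. Let $\Lambda_i\subset V_{i-1}^-\oplus V_i$ be Lagrangian, and let $\pi_i$ be the projection onto $\Lambda_i^\perp$. Taking symplectic complements turns (T) into the following condition.

**(T′)** If $(v_{i-1},v_i)\in\Lambda_i$ for $j<i\le k$, and $v_j=0$ and $v_k=0$, then all these $v_i$ vanish.

To avoid zero modes we work on the cylinder with *antiperiodic* functions, $\xi(z+2\pi)=-\xi(z)$. Any function supported in the unit disc extends to one.

**Proposition 2.1.** *Assume (T′). The operator*
$$\xi\longmapsto\Big(\partial_t\xi_i-J_i\partial_s\xi_i,\ \ \pi_i(\xi_{i-1},\xi_i)|_{\ell_i}\Big)$$
*is an isomorphism $\bigoplus\mathcal W^q(S_i)\to\bigoplus L^q(S_i)\oplus\bigoplus\mathcal W^q(\ell_i)$. Its inverse is bounded independently of $y_1\le\dots\le y_r$, and uniformly over compact families of linear data.*

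*Proof.* Let $(f,g)$ be the right side. On the whole cylinder, $\partial_t-J_i\partial_s$ is an isomorphism $W^{1,q}\to L^q$. Extend $f_i$ by zero and solve there. This reduces us to $f=0$, with a controlled change in $g$.

Expand in the modes $e^{\sqrt{-1}ms}$, $m\in\mathbb Z+\frac12$. Let $V_i^{\uparrow}$ and $V_i^{\downarrow}$ be the eigenspaces of $\sqrt{-1}\,mJ_i$ in $V_i\otimes\mathbb C$ for the eigenvalues $-|m|$ and $|m|$. They depend only on the sign of $m$. The $m$-th coefficient of a holomorphic $\xi_i$ is
$$e^{-|m|(t-y_i)}a_i+e^{-|m|(y_{i+1}-t)}b_i,\qquad a_i\in V_i^\uparrow,\quad b_i\in V_i^\downarrow,\quad a_0=b_r=0.$$
This also describes an arbitrary function on a patch of width zero. Put $\theta_i=e^{-|m|(y_{i+1}-y_i)}\in[0,1]$. The seam equations become
$$\pi_i(\theta_{i-1}a_{i-1}+b_{i-1},\ a_i+\theta_ib_i)=\hat g_i(m).\tag{3}$$
This system is square, of size $\frac12\sum_{i=1}^r(\dim V_{i-1}+\dim V_i)$.

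We claim that it is invertible for every $(\theta_1,\dots,\theta_{r-1})$ in the **closed** cube $[0,1]^{r-1}$. Suppose $\hat g=0$. Up to a sign depending only on $m$, the Hermitian form $\sqrt{-1}\,\omega_i(v,\bar v)$ equals $|v^\uparrow|^2-|v^\downarrow|^2$. Since $\Lambda_i$ is Lagrangian,
$$\theta_{i-1}^2|a_{i-1}|^2-|b_{i-1}|^2=|a_i|^2-\theta_i^2|b_i|^2.$$
Summing over $i$ gives
$$|b_0|^2+|a_r|^2+\sum_{i=1}^{r-1}(1-\theta_i^2)\big(|a_i|^2+|b_i|^2\big)=0.$$
So $a_i=b_i=0$ whenever $\theta_i<1$. On each maximal run of indices with $\theta_i=1$, condition (T′) gives $a_i+b_i=0$, and hence $a_i=b_i=0$. This proves the claim.

For each sign of $m$, the inverse matrix of (3) is therefore a smooth function on the cube. Each $\theta_i$ is monotone in $|m|$. So the inverse matrix, as a function of $m$, is bounded and has total variation bounded independently of the widths. By M. Riesz's theorem and summation by parts, it is a uniformly bounded Fourier multiplier on $L^q$ of the circle. It commutes with translations, so it is also uniformly bounded for the norm (2).

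Thus the functions with coefficients $a_i$ and $b_i$ are bounded by $C\|g\|$ in the norm (2). The two-sided Poisson extension, with multiplier $e^{-|m||t-y|}$, is bounded from this norm to $W^{1,q}$ of the whole cylinder. Each $\xi_i$ is the restriction of a sum of at most two such extensions. Taking real parts gives a solution with the required bound. Injectivity follows from the claim. ∎

## 3. Small discs and long annuli

Write $\mathbb D_R$ for the disc of radius $R$. For fixed heights, a solution of class $\mathcal W^3_{\rm loc}$ is smooth. Indeed, near any point there is at most one line of seams. Folding along it gives an ordinary elliptic problem with boundary on a sheet of some $L_{jk}$. The content of this section is uniformity in the heights.

**Lemma 3.1.** *There are $\epsilon_*,\epsilon_0,C>0$ with the following property. Let $u$ be smooth on $\mathbb D_1$, satisfy the seam conditions, and have oscillation $\sigma\le\epsilon_0$. Suppose $|\partial_tu_i-J_i\partial_su_i|\le\epsilon_*|\partial_su_i|+h$ for a constant $h$. If $c_i$ is a value of $u_i$, then in normal coordinates*
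$$\|u_i-c_i\|_{\mathcal W^4(S_i\cap\mathbb D_{1/2})}\le C(\sigma+h).$$

*Proof.* Let $j,\dots,k$ be the patches meeting the disc. By compactness, if $\epsilon_0$ is small then the maps and lifts stay close to one point of $L_{jk}$ (of $M_j$, if $j=k$). Use coordinates and linear data at that point, and put $\xi=u-c$. For $\epsilon_0$ small in terms of $\epsilon_*$, we have
$$|\partial_t\xi-J\partial_s\xi|\le2\epsilon_*|\partial_s\xi|+2h,\qquad|\pi\xi(s)-\pi\xi(s')|\le\epsilon_*|\xi(s)-\xi(s')|.$$
The second inequality holds along each seam, because short secants of a sheet are almost tangent to it.

Let $\chi$ be a cutoff supported in $\mathbb D_1$ and equal to $1$ on $\mathbb D_{1/2}$. Then
$$|\chi\pi\xi(s)-\chi\pi\xi(s')|\le\epsilon_*|\chi\xi(s)-\chi\xi(s')|+C\sigma|\chi(s)-\chi(s')|.$$
Proposition 2.1 and (2) give $\|\chi\xi\|_{\mathcal W^4}\le C\epsilon_*\|\chi\xi\|_{\mathcal W^4}+C(\sigma+h)$. Choose $\epsilon_*$ small and absorb the first term. ∎

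From now on $\epsilon_*$ is small compared with the reciprocals of the bounds in Proposition 2.1 for $q=3,4$. We require $|J_{i,\tau}-J_i|\le\epsilon_*/2$.

The lemma gives bounded $W^{1,4}$ extensions. So we can pass to uniform and weak $W^{1,4}$ limits while the heights vary. The seam conditions and the equation pass to such limits.

**Lemma 3.2.** *For each $\eta>0$ there is $\epsilon>0$ such that every quilt on $\mathbb D_2$ with energy at most $\epsilon$ has oscillation at most $\eta$ on $\mathbb D_{1/2}$.*

*Proof.* We may assume $\eta\le\epsilon_0$. Take counterexamples $u_n$ with energy tending to zero. Among the discs with centre $z\in\mathbb D_1$ and radius $R$ on which the oscillation exceeds $\eta$, the infimum of $R/(1-|z|)$ lies in $(0,\frac12]$. Choose a disc within a factor $\frac32$ of the infimum, and rescale it to $\mathbb D_1$. Then every disc of radius $\frac17$ centred in $\overline{\mathbb D}_1$ has oscillation at most $\eta$.

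By Lemma 3.1, a subsequence converges uniformly near $\overline{\mathbb D}_1$, and the heights converge. The limit has zero energy, so it is constant on patches of positive width. Along a line of collapsed patches it is a continuous path in $L_{jk}$ with constant image in $M_j\times M_k$. By (T) this path is constant. So the oscillation on $\mathbb D_1$ tends to zero, a contradiction. ∎

Consider an annulus crossed by the seams $j+1,\dots,k$ close to the real axis. It has two outer pieces, and a left and a right piece for each inner patch. (If $j=k$ there is one piece.) A point $c\in C_{jk}$ assigns a constant to each piece. **These constants solve the problem exactly, whatever the heights are.**

The *model operator* at $c$ is the linearization at $c$ on $\mathbb C\setminus0$, with all heights zero and constant $\tau$. By (T′), the inner components are determined linearly by the outer ones. Folding and passing to logarithmic coordinates gives a translation-invariant Cauchy–Riemann operator on a strip with Lagrangian boundary conditions, or on a cylinder if $j=k$.

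Its asymptotic operator is self-adjoint with kernel $T_cC_{jk}$. By (C) and compactness, the nonzero spectrum stays uniformly away from $0$. For small $\mu>0$, eigenfunction expansion and local elliptic estimates give two standard facts.

* **(M1)** A homogeneous solution that is $O(|z|^\mu+|z|^{-\mu})$ is a constant in $T_cC_{jk}$.
* **(M2)** The inhomogeneous equation, with homogeneous seam conditions, has a bounded solution operator from $L^4$ to $\mathcal W^4$. Here the norms are suprema over rescaled dyadic annuli, weighted by $|z|^{\mu}$ or by $|z|^{-\mu}$.

**Lemma 3.3.** *There are $\epsilon_2,\mu,C>0$ with the following property. Let $u$ be a quilt on $\{R_1<|z|<R_2\}$, where $0\le4R_1<R_2\le\infty$, involving only the patches $j,\dots,k$. Assume that:*

* *$|y_i|\le\epsilon_2R_1$ for $j<i\le k$;*
* *$\tau$ varies by at most $\epsilon_2$ on each outer piece;*
* *the oscillation on every annulus $\{R\le|z|\le2R\}$ is at most $\epsilon_2$.*

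*Then there is $c\in C_{jk}$ with*
$$\operatorname{dist}(u(z),c)\le C\big((R_1/|z|)^{2\mu}+(|z|/R_2)^{2\mu}\big).$$
*For $2R_1\le|z|\le R_2/2$, the same bound holds for the rescaled $\mathcal W^4$ norm of $u-c$ on the disc of radius $|z|/8$ about $z$.*

*Proof.* Let $\sigma(n)$ be the oscillation on $\{2^n\le|z|\le2^{n+1}\}$. Choose a value of $u$ on each piece of this annulus. These values satisfy the equations of $C_{jk}$ up to $O(\sigma(n))$. By (C), they lie within $O(\sigma(n))$ of a point $c(n)\in C_{jk}$.

We claim that, for $T$ large and $\epsilon_2$ small,
$$\sigma(n)\le\tfrac12\max_{|n'-n|\le T}\sigma(n')\tag{4}$$
whenever all these annuli lie in the domain.

Otherwise take counterexamples with $T\to\infty$ and $\epsilon_2\to0$, rescaled so that $n=0$. The functions $(u-c(0))/\sigma(0)$ are $O(1+|\log|z||)$. By Lemma 3.1, a subsequence converges locally uniformly to a homogeneous solution of a model problem. The limit has oscillation $1$ on $\{1\le|z|\le2\}$. This contradicts (M1).

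Iterating (4) shows that $\sigma(n)$ decays geometrically with the distance from the ends. Decrease $\mu$ so that $2\mu$ is below this rate. Take $c=c(n)$ for a middle value of $n$, or the limit of $c(n)$ along an infinite end. Summing the oscillations gives the first bound. Lemma 3.1 gives the second. ∎

Lemmas 3.2 and 3.3 show that a finite energy quilt has a limit in $C_{jk}$ at each puncture and at $\infty$, with error $O(w^{2\mu})$. For $r=2$, the existence of the limit is Bottman's theorem [B1].

## 4. Proof of Theorem B

### 4.1 Function spaces

Fix a small $w_0$. The set $\{w<w_0\}$ is a union of *necks* $e$. Each node has a neck with two halves, joined along the middle circle if $\lambda_p>0$. Each marked point, and the root's $\infty$, has a neck with one half. Let $c_e^0\in C_e$ be the limit of $u^0$ in the neck $e$, where $C_e$ is the relevant $C_{jk}$.

A *cell* is a disc of radius $\kappa\rho(z)$ about a point $z$, rescaled to unit size. Here $\kappa$ is small and fixed.

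Choose smooth $C^0$-approximations $\bar u_i,\bar\gamma_i$ of $u_i^0,\gamma_i^0$ that equal $c_e^0$ on the pieces of $\{w<3w_0\}$. Extend them to distance $4\kappa\rho$ from their patches and seams. For $b$ near $0$, they are then defined on the patches and seams of $\Sigma_b$. Let $G_i(z,\cdot)$ be a defining function for the sheet of $L_i$ through $\bar\gamma_i(z)$, with values in its normal space. We take it locally independent of $z$ on the necks.

For $q\in\{3,4\}$ and $\nu\in\{\mu,2\mu\}$, let $X_b^{q,\nu}$ consist of triples $x=(a,c,\xi)$. Here $a\in E$, $c\in\bigoplus_eT_{c_e^0}C_e$, and $\xi_i$ is a section of $\bar u_i^*TM_i$ over $S_i$. Let $Y_b^{q,\nu}$ consist of pairs $(f,g)$, with $f$ defined on the patches and $g$ on the seams. The norms are
$$\|x\|_{q,\nu}=|a|+|c|+\sup_{\rm cells}w^{-\nu}\|\xi\|_{\mathcal W^q},\qquad\|(f,g)\|_{q,\nu}=\sup_{\rm cells}w^{-\nu}\big(\|f\|_{L^q}+\|g\|_{\mathcal W^q}\big).$$
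We also put $|x|_0=|a|+|c|+\sup w^{-\mu}|\xi|$.

Let $\hat c_e$ be a local parametrization of $C_e$ by its tangent space, written in normal coordinates, with $d\hat c_e(0)$ the inclusion. Let $\beta_e$ be a fixed cutoff equal to $1$ on the neck and supported in $\{w<2w_0\}$. To $x$ we associate
$$u=\exp_{\bar u}\Big(\xi+\sum_e\beta_e\hat c_e(c_e)\Big),\qquad F_b(x)=\Big(\rho\,(d\exp)^{-1}(\partial_tu-A\partial_su-H),\ G(u)\Big).$$

On a neck, in coordinates, the two components are
$$\rho\big(\partial_t\xi-J_\tau(\hat c+\xi)\partial_s\xi\big)\qquad\text{and}\qquad G(\hat c+\xi)-G(\hat c),$$
since $G(\hat c)=0$. Both are linear in $(\xi,\nabla\xi)$ with coefficients smooth in $(c,\xi)$. By the properties listed in Section 2, $F_b:X_b^{q,\nu}\to Y_b^{q,\nu}$ is smooth where $a$, $c$ and $\sup|\xi|$ are small. On bounded sets, **$F_b$ and all its derivatives are bounded uniformly in $b$**. No $t$-derivative of $A$ or $H$ enters these bounds.

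By Lemma 3.3, $u^0$ corresponds to some $x^0=(0,0,\xi^0)\in X_0^{4,2\mu}$. We define $D_0=dF_0(x^0):X_0^{3,\mu}\to Y_0^{3,\mu}$.

On a component with coincident seams, (T) lets us eliminate $g$ and the collapsed patches. The kernel and cokernel are then those of the usual operator for the composed Lagrangian.

### 4.2 Transfer to nearby domains

Let $x=(a,c,\xi)\in X_0^{4,\nu}$. On each plane, use a partition of unity to extend $\xi$ to neighbourhoods of the patches, with comparable bounds on cells. Call the result $\tilde\xi_\alpha$.

Let $\psi_{\alpha,b}$ be a compactly supported diffeomorphism of $\mathbb C_\alpha$ which near each $p(0)$ is the translation to $p(b)$. We choose it to tend to the identity in $C^\infty$ as $b\to0$.

Let $\chi_\alpha$ equal $1$ on $\Sigma_b^\alpha$. In each adjacent glued neck, let it drop to zero over a dyadic annulus three quarters of the way along, in logarithmic scale. Put
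$$T_bx=\Big(a,\ c,\ \sum_\alpha\chi_\alpha\,\tilde\xi_\alpha\circ\psi_{\alpha,b}^{-1}\Big),$$
using parallel transport to identify nearby fibres. The choice of extension will not matter.

On $\operatorname{supp}\chi_\alpha$, the weight of $\Sigma_0$ is at most a constant times that of $\Sigma_b$. Hence $\|T_bx\|_{4,\nu}\le C\|x\|_{4,\nu}$. On $\operatorname{supp}d\chi_\alpha$, the ratio of these weights is $O(\lambda_p^{1/2})$.

Put $x_b=T_bx^0$ and $D_b=dF_b(x_b)$. The construction has the following two properties.

* **(G1)** On $\{w\ge\theta\}$, the patches and seams converge as $b\to0$. On the common part of the patches, the first-order coefficients of $D_b$ converge boundedly almost everywhere, and the zeroth-order coefficients converge in $L^4$. The seam coefficients converge uniformly.
* **(G2)** On cells in $\{w\le\theta\}$, the seams lie within $O(\theta)$ of a single horizontal line through the centre of the neck. In particular the inner patches have area $O(\theta)$. On the outer patches and the seams, the coefficients tend to those of the model operator, uniformly over cells, as $(\theta,b)\to(0,0)$. The terms of $D_b$ involving $(a,c)$ are bounded in $Y_b^{4,2\mu}$.

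Call a sequence $(f_n,g_n)$ *negligible* if it is bounded in $Y^{4,\mu}$ and
$$\sup_{\rm cells}w^{-\mu}\big(\|f_n\|_{L^1}+\sup|g_n|\big)\to0.$$
**A negligible sequence tends to zero in $Y^{3,\mu}$.** For $f_n$ this follows by interpolation. For $g_n$, cut off on a doubled cell and use the compact embedding $W^{3/4,4}\subset W^{2/3,3}$ on a bounded interval.

In particular, a sequence is negligible if it is bounded in $Y^{4,2\mu}$ and, on each $\{w\ge\theta\}$, we have $f_n\to0$ in $L^1$ and $g_n\to0$ uniformly. This applies to $F_b(x_b)$, so
$$\|F_b(x_b)\|_{3,\mu}\to0\qquad(b\to0).\tag{5}$$

On a neck with $\lambda_p>0$, the variable $c_e$ is redundant, and we normalize it as follows. By (T′), $T_{c_e^0}C_e$ is a subspace of $TM_j\oplus TM_k$. Evaluate $\xi_j$ at the bottom of the middle circle and $\xi_k$ at the top. Project the pair orthogonally to $T_{c_e^0}C_e$ and multiply by $\lambda_p^{-\mu/2}$. Call the result $\mathcal N_e(x)$. The map $\mathcal N=(\mathcal N_e)$ is uniformly bounded on $X_b^{3,\mu}$. Since $x_b$ is bounded with weight $2\mu$, we have $\mathcal N(x_b)\to0$.

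### 4.3 Linear theory

**Lemma 4.1.** *The following hold uniformly for $b$ near $0$.*

1. *If $x\in X_b^{3,\mu}$ and $D_bx\in Y_b^{4,\mu}$, then $\|x\|_{4,\mu}\le C(\|D_bx\|_{4,\mu}+|x|_0)$.*
2. *If $\|y\|_{3,\mu}\le1$, there is $x$ with $\|x\|_{3,\mu}\le C$ and $y-D_bx=(f,0)$, where $|f|\le Cw^\mu$. For fixed $b$, these $f$ form a precompact subset of $L^3_{\rm loc}$.*

*Proof.* Rescale a sufficiently small subdisc of a cell to unit size, and compare the part of $D_b$ acting on $\xi$ with an operator from Proposition 2.1. The first-order coefficients differ by $O(\epsilon_*)$. The zeroth-order coefficients are small in $L^4$, and the seam coefficients differ by a term small in $\mathcal W^4$. This follows by scaling from the bound on $x_b$, so the size of the subdisc can be chosen uniformly.

Cut off the difference. We obtain an operator on the cylinder that agrees with $D_b$ on $\mathbb D_{1/2}$. The same Neumann series inverts it for $q=3$ and for $q=4$.

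For (1), apply the inverse to cutoffs of $\xi$. The commutators are bounded by $\sup|\xi|$.

For (2), split $y=\sum y_n$ by a partition of unity subordinate to such discs, with bounded overlap. Let $\xi_n$ solve the local equation with right side $y_n$. Put $\xi=\sum\chi_n\xi_n$, where $\chi_n=1$ on $\operatorname{supp}y_n$. The seam equations contain no derivatives, so they commute with $\chi_n$. The only error is $\rho\sum(\partial_t\chi_n-A\partial_s\chi_n)\xi_n$. It has the stated properties because the $\xi_n$ satisfy uniform weighted Hölder bounds. ∎

**Lemma 4.2.** *Suppose $b_n\to0$, $D_{b_n}x_n=0$, $\mathcal N(x_n)=0$ and $|x_n|_0=1$. Then a subsequence converges locally uniformly to a nonzero element of $\ker D_0$.*

*Proof.* By Lemma 4.1(1), $x_n$ is bounded in $X^{4,\mu}$. By (G1), a subsequence converges to an element of $\ker D_0$. Suppose the limit is zero. Then $a_n,c_n\to0$, and there are points $z_n$ in one neck with $w(z_n)\to0$ and $|\xi_n(z_n)|\ge\frac12w(z_n)^\mu$.

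Rescale the neck so that $z_n$ lies on the unit circle, and divide $\xi_n$ by $w(z_n)^\mu$. By (G2), a subsequence converges to a homogeneous solution $\zeta$ of the model problem. The uniform Hölder bound gives $\zeta\ne0$, even if $z_n$ lies in a collapsing patch. By (M1), $\zeta$ is a constant in $T_{c_e^0}C_e$.

If the middle circle is absent or escapes to $0$ or $\infty$, then $|\zeta|\le C|z|^{\mu}$ or $|\zeta|\le C|z|^{-\mu}$, so $\zeta=0$. Otherwise $\mathcal N_e(x_n)=0$ passes to the limit, and again $\zeta=0$. This is a contradiction. ∎

**Lemma 4.3.** *$D_0$ is Fredholm. Its image has a complement spanned by elements $(f,0)$ with $f$ smooth and compactly supported in the interiors of the patches.*

*Proof.* Suppose the kernel were infinite-dimensional. Choose $x_n\in\ker D_0$ with $|x_n|_0=1$ and $a_n=c_n=0$, vanishing at the first $n$ points of a countable dense subset of the patches. This contradicts Lemma 4.2 with $b_n=0$.

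Now let $\|y\|_{3,\mu}\le1$. By Lemma 4.1(2) we may replace $y$ by $(f,0)$. On each half-neck, use (M2) to solve the model equation with right side $f\cdot1_{\{w\le\theta\}}$ on the outer patches. Extend the solution to neighbourhoods of the model patches. Multiply it by a cutoff equal to $1$ for $w\le\theta$ and supported in $\{w\le2\theta\}$. For the resulting $\xi$,
$$(f,0)-D_0\xi=(f',0)+y'.$$
Here $f'$ consists of $f\cdot1_{\{w>\theta\}}$ and the commutator with the cutoff. For fixed $\theta$, it lies in a precompact set of $L^3$ functions with fixed compact support. The remainder $y'$ is negligible as $\theta\to0$, uniformly in $y$. This follows from (G2) and the Hölder continuity of the extension.

Fix $\theta$ so that $\|y'\|_{3,\mu}\le\frac14$. Choose a finite-dimensional space $E'$ of smooth interior sections that approximates every $f'$ within $\frac14$. Then each $y$ in the unit ball lies within $\frac12$ of some $D_0x+e'$, with $x$ and $e'\in E'$ uniformly bounded. Iterating gives $Y_0^{3,\mu}=\operatorname{im}D_0+E'$. ∎

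This proves Theorem B(1).

A kernel element with $a=0$ that does not move any patch of positive width is zero, by (T′). So tuples $\Pi$ as in B(2) exist. From now on, $(D_0,d\Pi)$ is an isomorphism.

**Lemma 4.4.** *For $b$ near $0$, the operator $\mathcal D_b=(D_b,d\Pi,\mathcal N)$ is invertible on $X_b^{3,\mu}$, with uniformly bounded inverse.*

*Proof.* Injectivity follows from Lemma 4.2. For the rest, it suffices to solve $\mathcal D_bx=(y,k,n)$ up to an error $\frac12$, with $\|x\|_{3,\mu}\le C$, whenever the right side has norm at most $1$. Iteration then gives an exact solution.

For $m\in T_{c_e^0}C_e$, the element $(0,m,-\beta_em)$ lies in the kernel of $(D_b,d\Pi)$. Its norm is at most $C\lambda_p^{-\mu/2}|m|$, and $\mathcal N_e$ sends it to $-\lambda_p^{-\mu/2}m$. So the component $n$ can be corrected at bounded cost, and we ignore it. By Lemma 4.1(2), we may assume $y=(f,0)$ with $|f|\le Cw^\mu$.

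Cut $f$ along the middle circles. Pull the parts back by $\psi_{\alpha,b}$, extend by zero, and restrict to the patches of $\Sigma_0$. Call the result $f_0$. Solve $D_0x=(f_0,0)$ and $d\Pi\,x=k$. By Lemma 4.1(1), $\|x\|_{4,\mu}\le C$.

The error $D_bT_bx-(f,0)$ is bounded in $Y_b^{4,\mu}$. It has four sources.

1. The derivatives of $\chi_\alpha$ contribute $O(\lambda_p^{\mu/2})$.
2. The patches of $\Sigma_b$ differ from the transported patches of $\Sigma_0$. On each cell meeting $\operatorname{supp}\chi_\alpha$, the difference has area $o(1)$.
3. On these cells the seams are displaced by $o(1)$. By Hölder continuity, this changes the seam component by $o(1)\,w^\mu$ in the supremum norm.
4. The coefficients differ. By (G1) and (G2), this contributes $o(1)\,w^\mu$ in $L^1$ on patches and in the supremum norm on seams.

So the error is negligible as $b\to0$, uniformly in the data. Also $d\Pi\,T_bx-k\to0$ uniformly. For $b$ near $0$ the total error is at most $\frac12$. ∎

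### 4.4 The nonlinear problem

Put $\mathcal F_b=(F_b,\Pi,\mathcal N)$ and $k^0=\Pi(x^0)$. We apply the inverse function theorem, using Lemma 4.4, equation (5) and the uniform bounds on derivatives.

It gives $R>0$, independent of $b$, such that $\mathcal F_b$ is injective with invertible derivative on the ball of radius $R$ about $x_b$ in $X_b^{3,\mu}$. For $(b,k)$ near $(0,k^0)$, this ball contains a solution of
$$\mathcal F_b(x(b,k))=(0,k,0),\qquad\text{and}\qquad\|x(b,k)-x_b\|_{3,\mu}\to0\ \text{ as }(b,k)\to(0,k^0).$$
All $k$-derivatives of $x(b,k)$ are bounded uniformly in $b$. The associated map is smooth and has finite energy. It defines a point $\mathfrak g(b,k)\in Z$, which tends to $(0,0,u^0)$ as $(b,k)\to(0,k^0)$.

**Every nearby solution is glued.** Let $(b_n,a_n,u_n)\to(0,0,u^0)$ in $Z$. On each neck, Lemma 3.3 gives $c_n'\to c_e^0$ in $C_e$ with $u_n-c_n'=O(w^{2\mu})$ in $\mathcal W^4$ on cells. If $\lambda_p>0$, the finite-dimensional implicit function theorem lets us move $c_n'$ by $O(\lambda_p^{\mu})$ to arrange $\mathcal N_e=0$. This preserves the bound, since $w\ge\lambda_p^{1/2}$ on the neck. Off the necks we use Lemma 3.1.

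So $u_n$ is represented by an $x_n$ that is bounded in $X^{4,2\mu}$ and has $\mathcal N(x_n)=0$. The difference $\zeta_n=x_n-x_{b_n}$ tends to zero locally uniformly, so $|\zeta_n|_0\to0$. Write
$$0=F_{b_n}(x_n)=F_{b_n}(x_{b_n})+D_{b_n}\zeta_n+Q_n.$$
The remainder $Q_n$ is bounded in $Y^{4,2\mu}$. The equation is affine in first derivatives. So on $\{w\ge\theta\}$, the interior part of $Q_n$ is bounded by $C|\zeta_n|_0$ times a function bounded in $L^4$. Its seam part is bounded by $C|\zeta_n|_0^2$.

Thus $Q_n$ is negligible, and $\mathcal D_{b_n}\zeta_n\to0$. Lemma 4.4 gives $\|\zeta_n\|_{3,\mu}\to0$. Hence $x_n=x(b_n,\Pi(x_n))$ for large $n$. It follows that $(b,\Pi)$ is injective on some closed neighbourhood $U$ of $(0,0,u^0)$.

**Continuity.** Choose an open neighbourhood $V$ of $(0,k^0)$ with $\mathfrak g(V)\subset\operatorname{int}U$. Let $(b_n,k_n)\to(b,k)$ in $V$. The bound in $X^{3,\mu}$ gives equicontinuity on cells and decay on necks. So every subsequence of $\mathfrak g(b_n,k_n)$ has a further subsequence that converges in $Z$. The limit lies in $U$ and has coordinates $(b,k)$, so it equals $\mathfrak g(b,k)$.

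Thus $\mathfrak g$ is continuous. It is inverse to $(b,\Pi)$ on the open set $\operatorname{int}U\cap(b,\Pi)^{-1}(V)$.

A coordinate function composed with $\mathfrak g$ is continuous in $(b,k)$ and uniformly bounded in $C^\infty$ as a function of $k$. By Arzelà–Ascoli, its $k$-derivatives are jointly continuous. This proves B(2).

Finally, up to equivalence of norms, the linearized operator of $\mathfrak g(b,k)$ on its own domain is $dF_b(x(b,k))$ restricted to $\ker\mathcal N$. Since $d\mathcal F_b$ is invertible, this operator is surjective with a $d$-dimensional kernel. This proves B(3). ∎

*Remark.* At a node off the seams, the usual complex gluing parameter is our $\lambda_p$ together with a rotation of the spheres above the node. One applies the theorem to all rotations of $u^0$, with the auxiliary data rotated too. Uniqueness patches these charts over the compact torus of angles.

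## 5. Proof of Theorem A

Let $\epsilon_1$ be the constant of Lemma 3.2 for $\eta=\epsilon_0$. In any sequence of affine coordinates, we may pass to a subsequence so that the heights and marked points converge, possibly to infinity, and the energy measures converge weakly.

Call a point *special* if it is a limit of marked points or an atom of mass at least $\epsilon_1$. There are finitely many. Away from them, Lemmas 3.1 and 3.2 give locally uniform and weak $W^{1,4}$ convergence to a quilt $u$. There $u_n^*\omega\to u^*\omega$ weakly, by weak continuity of Jacobians.

Fix $\hbar<\epsilon_1$ so small that an annulus of energy at most $\hbar$ satisfies the oscillation hypothesis of Lemma 3.3 away from its boundary.

**One rescaling step.** Let $p$ be special, with mass $m\ge0$. Choose a small disc $U$ about $p$ such that:

* $U$ meets no other special point, and no limiting seam that misses $p$;
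* $u$ has energy less than $\hbar/2$ on $U$;
* $\tau$ varies by less than $\epsilon_2$ on the outer patches in $U$.

Let the *core* be a smallest closed disc with the following three properties. It meets every seam tending to the horizontal line through $p$. It contains every marked point tending to $p$. The energy of $u_n$ in $U$ outside it is at most $\hbar$. Call its centre $p_n$ and its radius $\lambda_n$.

Any fixed small disc about $p$ has these properties for large $n$, so $\lambda_n\to0$. Also $p_n\to p$, because either $m>\hbar$ or a marked point tends to $p$.

If $\lambda_n=0$ along a subsequence, then $p$ is the limit of a single marked point lying on all these seams. Lemma 3.3 with $R_1=0$ gives convergence there, and we stop.

Otherwise attach a child with coordinate $(z-p_n)/\lambda_n$, and pass to the limit in that coordinate. Lemma 3.3 applies between the core and $\partial U$, with $R_1=\lambda_n/\epsilon_2$. It shows that the limits at the node match. It also shows that oscillation and energy tend to zero in the neck.

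**Termination.** No special point $p'$ of the child can lie on all its seams, absorb all its marked points, and have mass at least $m-\hbar/2$. If it did, the disc of radius $\frac12$ about $p'$ would have the three properties for large $n$. This contradicts minimality of the core.

So the quantity
$$\#\text{seams}+\#\text{marked points}+2m/\hbar$$
drops by at least $1$ from $p$ to each $p'$. Repeating the step therefore terminates.

**Stability.** If the child has zero energy, its masses sum to $m$. It has a special point because $p$ was special. By the previous paragraph, it cannot have just one special point lying on all its seams. So it is stable.

**The root.** Apply the same construction with $U=\mathbb C$, using all seams and marked points, and normalize the core to be the unit disc. The core has positive radius. Otherwise Lemma 3.3 with $R_1=0$ and $R_2=\infty$ would show that $u_n$ has zero energy and is unstable. The same lemma controls the end at $\infty$.

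Stability of the root follows as before, with one extra case. If there are no marked points and the total energy tends to zero, then Lemmas 3.1 and 3.2 on arbitrarily large discs show that $u_n$ is constant for large $n$. This is excluded by stability of $u_n$. ∎

## 6. Proof of Theorem C and Corollary D

The sequences $(L,K\times\Delta_M)$ and $(L,K\times\Delta_M,Q)$ satisfy (T) and (C).

Outside a compact set the almost complex structure splits. There the $M$-components join across the second seam to form a holomorphic map. In the diagonal case the $N$-component unfolds in the same way. So the maximum principle keeps all quilts in a fixed compact set.

By Stokes' theorem, the energy of a disc or quilted disc is the action of its output minus the actions of its inputs. The analogous formula holds for strips. Hence the energy and the number of inputs are bounded.

For a component $u_\alpha$, let $\Gamma_\alpha$ be the group of affine maps preserving its seams. It has dimension $2$ if the seams form a single line, and dimension $1$ otherwise. Define
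$$\operatorname{vdim}u_\alpha=\operatorname{ind}D_0+\#\{\text{special points}\}-\dim\Gamma_\alpha,$$
with the index taken for $E=0$.

To move the special points, pull back by $(s,t)\mapsto(s+\sum_pa_p\chi_p(s,t),\,t)$, where $\chi_p$ is a cutoff equal to $1$ near $p$. This gives an equation of the form (1). In this section, *regular* means that the operator including these parameters is surjective.

### 6.1 Transversality

**Lemma 6.1.** *For generic $J_{P,\tau}$, all quilted discs are regular.*

*Proof.* Let $(v,u)$ be a quilted disc, with $v$ the strip in $P$ and $u$ the half-plane in $M$. The strip $v$ is nonconstant. Otherwise its value would lie in $K\times M$, so it would not be a double point of $L$, and the output could not be a chord.

Vary $J_{P,\tau}$ for $\tau>0$ in a fixed compact neighbourhood of $L$. By the Sard–Smale theorem, it suffices to show that the universal linearization is surjective. Its image is closed, by Lemma 4.3. Take a functional annihilating the image. On compactly supported elements $(f,0)$ it is represented by a pair $(\eta_P,\eta_M)\in L^{3/2}_{\rm loc}$, which solves the adjoint equation in the interior.

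We use the regular point theorem [FHS, Thm. 4.3], which concerns only the interior of a strip with limits at its ends. It says that the points where $\partial_sv\neq0$ and
$$v(s,t)\notin v\big(([-\infty,\infty]\setminus\{s\})\times\{t\}\big)$$
form an open dense set. As in [FHS, §5], variations of $J_{P,\tau}$ concentrated near $(t,v(s,t))$ force $\eta_P$ to vanish on an open set. By unique continuation, $\eta_P=0$.

Let $\xi_M$ be any compactly supported section on the closed half-plane. Extend $(0,\xi_M)$ from the seam into the strip, and cut it off before the lower boundary. The resulting pair satisfies both linearized seam conditions. Hence $\int\langle\eta_M,D\xi_M\rangle=0$, with no boundary condition on $\xi_M$.

So the extension of $\eta_M$ by zero solves the adjoint equation across the seam, and $\eta_M=0$ by unique continuation. By Lemma 4.3, the functional vanishes. ∎

### 6.2 Degenerations

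Apply Theorem A to a sequence of quilted discs, or to a sequence of stable quilted strips with $\delta\to0$. In the second case the limit may contain planes on which all three seams coincide. Their outer targets are points, and we call them *trivial*. They record the breaking of Floer strips.

Consider a node that does not lie on a trivial plane. Its action is the energy of the subtree above it plus the actions of the marked inputs in that subtree. By stability this sum is positive. So the node is a chord of $L$ or of $\Lambda$. In particular there are no spheres, and no discs on the embedded Lagrangians $K\times\Delta_M$ and $Q$.

Every nontrivial component has positive energy. A stable constant disc would have two consecutive inputs of opposite action. A constant quilted disc or strip with an input is excluded by general position.

Thus every nontrivial component is a regular disc, strip or quilted disc, and has $\operatorname{vdim}\ge0$. On a trivial plane $D_0$ is invertible by (T′), and there are at least two nodes. So it too has $\operatorname{vdim}\ge0$.

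At every node $C_e$ is zero-dimensional near $c_e^0$, so the nodal operator is the direct sum of the operators of the components. By Theorem B(1) and B(3), its index equals that of $u_n$ for large $n$. A tree has one node fewer than it has planes. Therefore
$$\operatorname{vdim}u_n=\sum_\alpha\operatorname{vdim}u_\alpha+\#\{\text{planes whose seams form a single line}\}.\tag{6}$$

By (6), the space of rigid quilted discs is compact, hence finite. So $\Phi$ is defined. A sequence in a one-dimensional moduli space can degenerate only in two ways.

* **(I)** A rigid quilted disc, with a rigid disc on $L$ attached at one input.
* **(II)** A rigid disc on $\Lambda$ with $k\ge0$ inputs, with a rigid quilted disc attached at each input.

For quilted strips with $\delta\to0$ and $\operatorname{vdim}\le0$, equation (6) forces $\operatorname{vdim}=0$ and leaves one possibility.

* **(III)** A rigid strip for $(\Lambda,Q)$, with a rigid quilted disc attached at each input.

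There are finitely many configurations of each type.

### 6.3 Gluing

Let $u^0$ be one of these configurations, and take $B=[0,\delta_0)$. In case (I), the parameter $\delta\in B$ is the scale of the disc. In cases (II) and (III), put the first two seams of the root at heights $0$ and $\delta$. Put those of each child at heights $0$ and $1$, and set $\lambda_p=\delta$ at every node.

Let $E$ move all special points horizontally. Then $D_0$ is surjective. Since all components are rigid, its kernel has the dimension of $\Gamma=\prod\Gamma_\alpha$.

All components are nonconstant. So we can choose evaluation functions $\Pi$, away from the supports of the $\chi_p$, such that $g\mapsto\Pi(u^0\circ g)$ is a local diffeomorphism at $1\in\Gamma$. The orbit map is smooth in any chart from Theorem B over $b=0$, because coordinate functions are smooth in $g$. Hence $d\Pi$ is surjective on $\ker D_0$, and so bijective.

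Theorem B now gives, for each small $\delta$, exactly one solution near $u^0$ with $\Pi=\Pi(u^0)$. It is regular and depends continuously on $\delta$.

This condition fixes the parametrization. For $u$ near $u^0$, the map $g\mapsto\Pi(u\circ g)$ is $C^1$-close to the corresponding map for $u^0$, by interior regularity. So it takes the value $\Pi(u^0)$ at exactly one $g$ near $1$.

Conversely, suppose two parametrizations of one sequence both converge to $u^0$. The nonconstant limits of rescalings of the sequence are exactly the components of $u^0$. So the two parametrizations differ, in the limit, by an automorphism of $u^0$. This automorphism is trivial: components cannot be permuted, because they are ordered along the boundary, and a nonconstant finite energy component has trivial stabilizer in $\Gamma_\alpha$. The same observation shows that limits are unique up to reparametrization.

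Thus each configuration of type (I) or (II) is the limit of exactly one end of the one-dimensional moduli space, and all ends arise this way. Type (I) counts $\partial\Phi(x)$, and type (II) counts $\Phi(\partial x)$. For each input word the number of ends is even. Hence $\partial\Phi=\Phi\partial$, which is C(1).

For each small $\delta$, each configuration of type (III) gives exactly one regular quilted strip. Distinct configurations give distinct strips, and by §6.2 there are no other rigid strips. Hence $d_\delta=\Phi(d)$, which is C(2). ∎

### 6.4 Proof of Corollary D

Take
$$N=M_1\times M_1^-,\qquad M=M_0^-\times M_2,\qquad L=L_{01}\times L_{12},\qquad K=\Delta_{M_1},\qquad Q=L_0\times L_2.$$
Then $\Lambda=L_{01}\circ L_{12}$, and the quilted discs are figure eight bubbles folded along their middle line.

Since $L$ is embedded, $\mathcal A(L)=\mathbb F_2$. So C(1) says that $\mathbf 8=\Phi$ satisfies $\mathbf 8\circ\partial=0$. This is the Maurer–Cartan equation.

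By C(2), the differential of $CF((\Lambda,\mathbf 8),Q)$ equals the quilted differential $d_\delta$ for small $\delta$. Quilted Floer homology is independent of the widths and the almost complex structures [WW2]. Since $(K\times\Delta_M)\circ Q=K\times Q$ is embedded and exact, the homology of $d_\delta$ is $HF(L,K\times Q)$ by [WW1]. Unfolding along the diagonal identifies this group with $HF(L_0,L_{01},L_{12},L_2)$. ∎

## References

[AB] M. Abouzaid, N. Bottman, *Functoriality in categorical symplectic geometry*, arXiv:2210.11159.

[B1] N. Bottman, *Pseudoholomorphic quilts with figure eight singularity*, arXiv:1410.3834.

[B2] N. Bottman, *Moduli spaces of witch curves topologically realize the 2-associahedra*, J. Symplectic Geom. 17 (2019).

[BW1] N. Bottman, K. Wehrheim, *Gromov compactness for squiggly strip shrinking in pseudoholomorphic quilts*, Selecta Math. 24 (2018).

[BW2] N. Bottman, K. Wehrheim, *Adiabatic Fredholm theory*, arXiv:2412.01779.

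[EES] T. Ekholm, J. Etnyre, M. Sullivan, *Legendrian contact homology in $P\times\mathbb R$*, Trans. Amer. Math. Soc. 359 (2007).

[FHS] A. Floer, H. Hofer, D. Salamon, *Transversality in elliptic Morse theory for the symplectic action*, Duke Math. J. 80 (1995).

[F] K. Fukaya, *Unobstructed immersed Lagrangian correspondence and filtered $A_\infty$ functor*, arXiv:1706.02131.

[G] Y. Gao, *Lagrangian correspondences and the generalized Viterbo restriction functor*, arXiv:2011.05536.

[JKL] W. Jeong, D. Karabas, S. Lee, *Generation of immersed Lagrangians by cocores*, arXiv:2605.09082.

[LL] Y. Lekili, M. Lipyanskiy, *Geometric composition in quilted Floer theory*, Adv. Math. 236 (2013).

[M] S. Ma'u, *Gluing pseudoholomorphic quilted disks*, arXiv:0909.3339.

[MWW] S. Ma'u, K. Wehrheim, C. Woodward, *$A_\infty$ functors for Lagrangian correspondences*, Selecta Math. 24 (2018).

[MS] D. McDuff, D. Salamon, *J-holomorphic curves and symplectic topology*, AMS Colloquium Publications 52.

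[P] J. Pardon, *An algebraic approach to virtual fundamental cycles on moduli spaces of pseudo-holomorphic curves*, Geom. Topol. 20 (2016).

[WW1] K. Wehrheim, C. Woodward, *Floer cohomology and geometric composition of Lagrangian correspondences*, Adv. Math. 230 (2012).

[WW2] K. Wehrheim, C. Woodward, *Quilted Floer cohomology*, Geom. Topol. 14 (2010).

[Z] Z. Zhang, *Construction of holomorphic quilts in Cartesian product of closed surfaces*, arXiv:2409.19744; *Uniqueness of holomorphic quilts lifted from holomorphic bigons on surfaces*, arXiv:2504.09284.
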